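\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\bH{{\mathbb H}}
\def\bE{{\mathbb E}}
\def\fH{{\mathfrak H}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cW{{\mathcal W}}
\def\Tr{{\rm Tr}}
\def\vol{{\rm vol}}
\def\id{{\rm id}}
\def\Var{{\rm Var}}
\def\ve{\varepsilon}
\def\vs{\varsigma}

\begin{document}

\title{Type III spectral triples are conformal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Lipschitz-regular twisted spectral triple of summability
degree $n\geq 2$ over a crossed product always describes a conformal
action: the $n$-dimensional part of its Chern character lives on a
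rectifiable space with an invariant measurable conformal structure. The
twist is arbitrary, and the space is not assumed to be a manifold.
Consequently a foliation of codimension $n$ has a transverse fundamental
cycle of this kind only if its holonomy is measurably conformal. Among
closed smooth $n$-manifolds, only spheres carry examples of type III. A
hyperbolic group acting on its boundary $S^n$, preserving orientation,
carries one exactly when it acts geometrically on real hyperbolic space.
\end{abstract}

\maketitle

\section{Introduction}

A spectral triple $(\cA,\fH,D)$ with $D^{-1}\in\cL^{n,\infty}$ is the
noncommutative model of an $n$-dimensional Riemannian space, and its
volume is a trace on $\cA$. To reach algebras without a trace, Connes and
Moscovici \cite{CM} replaced the commutators $[D,a]$ by
$Da-\sigma(a)D$, where $\sigma$ is an automorphism. Their type III examples
come from diffeomorphisms of the circle, and the construction carries over
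to conformal groups in higher dimensions \cite{Mos}, \cite{PW}. They
singled out general foliations of higher codimension as the hardest
problem left open, observing that their twist accounts only for the
determinant of the Jacobian \cite[\S 4.3]{CM}. One may therefore ask whether
conformality is a feature of the known examples or of the notion itself.
After all, one is free to change the Hilbert space, the operator, the
twist, and even the smooth structure.
\smallskip

We shall prove that it is a feature of the notion. Consider a
Lipschitz-regular twisted spectral triple with $D^{-1}\in\cL^{n,\infty}$,
$n\geq2$, over the crossed product of a group $\Gamma$ with any dense
invariant subalgebra of $C(X)$, where $X$ is a compact metrizable space. Its
Chern character defines an $n$-dimensional current on $X$. \emph{This
current is rectifiable and carries a $\Gamma$-invariant measurable
conformal structure} (Theorem \ref{main}). The same holds for the holonomy
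of a foliation (Corollary \ref{foliation}). Only the phase of $D$ enters
the proof. Hence no change of the axioms can accommodate more general
holonomy, as long as it yields a Fredholm module whose summability degree
is the codimension.

Two rigidity theorems follow, for triples whose index pairing detects
the fundamental class. First, \emph{a closed smooth $n$-manifold carrying an
example of type III is homeomorphic to a sphere} (Theorem \ref{sphere}).
Secondly, \emph{a hyperbolic group with boundary $S^n$ which carries such
a triple, on any dense subalgebra, acts geometrically on $\bH^{n+1}$}
(Corollary \ref{lattice}). The second statement is a special case of a
description of the current for all hyperbolic groups: it is a sum of round
spheres, stabilized by cocompact Kleinian groups (Theorem \ref{kleinian}).
\smallskip

It is classical that a conformal structure defines a Fredholm module,
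from which it can be recovered through the Dixmier trace of $|[F,f]|^n$;
see \cite[IV.4]{book}, \cite{CST}, \cite{Baer}, and \cite{CS} for fractals.
There $F$ is a given geometric operator. Connes' reconstruction theorem
\cite{recon} starts from an abstract operator, but relies on axioms of
regularity, order one, finiteness and orientability, none of which is used
here. For general $F$, Puschnigg \cite{Pu} found obstructions to finite
summability for higher rank lattices; see \cite{FGM} for their bearing on
conformally equivariant triples, and \cite{EN}, \cite{DGL} for existence
results. These obstructions do not produce a geometric structure. The view
of trace forms as currents goes back to Helton and Howe \cite{HH} and to
Carey and Pincus \cite{CP}. Our sphere theorem is modelled on that of
Ferrand \cite{Fe} and Obata \cite{Ob} for smooth conformal structures. The
theorem on hyperbolic groups is modelled on those of Sullivan \cite{Su},
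Tukia \cite{Tu} and Bonk--Kleiner \cite{BK}, from which we take the idea of
magnifying a generic point by the group. They assume uniform
quasiconformality or an Ahlfors $n$-regular metric, and neither is
available in our situation.

\section{Two test cases}

\subsection{M\"obius groups}\label{mobius}
Let $\Gamma$ be a countable group of orientation preserving M\"obius
transformations of $S^n$. Let $D$ be the signature operator, acting on all
forms when $n$ is even and on even forms when $n$ is odd, and made
invertible by a smoothing perturbation. The formula
$U_\phi^*=|\phi'|^{n/2-j}\phi^*$ on $j$-forms defines a unitary
representation. The principal symbol of $U_\phi^*DU_\phi$ is
$|\phi'|^{-1}$ times that of $D$, and likewise for $|D|$. As in
\cite[\S2.3]{CM} and \cite{Mos}, the automorphism
$$
\sigma(fU^*_\phi)=|\phi'|\,fU_\phi^*
$$
therefore gives a Lipschitz-regular $\sigma$-spectral triple over
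$C^\infty(S^n)\rtimes\Gamma$, with $D^{-1}\in\cL^{n,\infty}$. Its index
pairing with the Bott class is $\pm2^{[n/2]}$.

\subsection{A product of two circles}\label{torus}
Let $\Gamma_1\times\Gamma_2$ act on $S^1\times S^1$, where the $\Gamma_i$
are cocompact Fuchsian groups. Each factor has its twisted spectral triple.
The product operator does not define one in the same way, since its two
terms are rescaled by different functions. This remark concerns only one
operator and one smooth structure. Theorem \ref{sphere} will show that no
two-dimensional substitute exists on any dense invariant subalgebra.

\section{Modules of dimension $n$ and their basic properties}

\subsection{Definitions}
We fix an integer $n\geq2$. The singular values of a compact operator $Y$
are denoted $s_k(Y)$, and $\|Y\|_p$ is its norm in the Schatten class
$\cL^p$. The Banach ideal $\cL^{n,\infty}$ is defined by
$s_k(Y)=O(k^{-1/n})$. Constants $C_n$ depend only on $n$, and all constants
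may change from line to line.

Let $F=F^*=F^{-1}$ act on a separable Hilbert space $\fH$. For even $n$
we assume given a grading $\gamma$ anticommuting with $F$, and for odd $n$
we put $\gamma=1$. Let $\cA_F$ be the $*$-algebra of bounded operators $a$
which commute with $\gamma$ and satisfy $[F,a]\in\cL^{n,\infty}$.

\begin{defn}
An {\rm $n$-dimensional module} over a compact metrizable space $X$
consists of $(\fH,F)$ as above, a unital $*$-representation of $C(X)$ in
$\fH$, and real continuous functions $x_1,x_2,\ldots$ which separate points
and act by elements of $\cA_F$. We write $\cB$ for the algebra of smooth
functions of finitely many $x_j$, and $\cB_U$ for its elements with compact
support in an open set $U$.

A homeomorphism $\phi:U\to V$ between open sets is a {\rm local symmetry}
if $f\mapsto f\circ\phi$ maps $\cB_V$ onto $\cB_U$, and if for each real
$k\in\cB_V$ there is $v\in\cA_F$ with
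\begin{equation}\label{implement}
v^*v=(k\circ\phi)^2,\qquad vv^*=k^2,\qquad
v\,(f\circ\phi)=f\,v\quad\forall f\in\cB_V .
\end{equation}
If a countable group $\Gamma$ acts on $X$ by such symmetries, with $U=V=X$,
we speak of a module over $(X,\Gamma)$.
\end{defn}

The inverse of a local symmetry is again one. The algebra $\cB$ is dense
in $C(X)$ and contains cutoff functions. For real $f\in\cB$ we have
\begin{equation}\label{duhamel}
[F,e^{itf}]=i\int_0^te^{isf}\,[F,f]\,e^{i(t-s)f}\,ds .
\end{equation}
Applying this first to linear combinations of the $x_j$ and using Fourier
inversion, one sees that $G\mapsto[F,G(x_1,\ldots,x_N)]$ is continuous from
$C^\infty(\R^N)$ to $\cL^{n,\infty}$. In particular $\cB\subset\cA_F$.

Here is the link with twisting. Suppose that $\Gamma$ acts on $X$, and that
$\cB_0\subset C(X)$ is a dense invariant $*$-subalgebra. Take a covariant
representation of $(C(X),\Gamma)$ and a $\sigma$-spectral triple over
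$\cB_0\rtimes\Gamma$ in it, of the parity of $n$, with
$D^{-1}\in\cL^{n,\infty}$. Assume that it is Lipschitz-regular, that is,
$|D|a-\sigma(a)|D|$ is bounded for all $a$. By \cite[Prop.~3.2]{CM} the
crossed product acts by elements of $\cA_F$, where $F=D|D|^{-1}$. Any
countable invariant separating family of real functions in $\cB_0$ then
gives a module over $(X,\Gamma)$, with $v=kU_\phi$ in \eqref{implement}.

\subsection{The fundamental current}
The Chern character is represented by the cyclic cocycle
$\tau(a_0,\ldots,a_n)=\Tr(\gamma F[F,a_0]\cdots[F,a_n])$ on $\cA_F$. For
$f_j\in\cB$ set
\begin{equation}\label{defT}
T(f_0\,df_1\cdots df_n)=c_n\sum_{\pi}{\rm sign}(\pi)\,
\tau(f_0,f_{\pi(1)},\ldots,f_{\pi(n)}),
\end{equation}
the sum being over permutations. We use two facts from \cite{ncdg},
which follow from the index formula of Part I and from Lemma 45 and
Theorem 46 of Part II.
\begin{itemize}
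\item[(T1)] For every real $\iota\in\cB^N$, \eqref{defT} induces a closed de
Rham current $\iota_*T$ on $\R^N$ supported in $\iota(X)$. Thus $T$ is a
functional on $n$-forms over $\cB$ which obeys the chain rule and vanishes
on exact forms.
\item[(T2)] Let $\Omega=\sum(-1)^jz_j\,dz_0\cdots\widehat{dz_j}\cdots dz_n$,
and let $\Omega_0$ be its multiple with integral $1$ over $S^n$. The constant
$c_n$ can be chosen so that, for any Fredholm module over $S^n$ with
$[F,z_j]\in\cL^{n+1}$, the number $T(\Omega_0)$ is the index pairing with
the Bott class. In particular it is an integer.
\end{itemize}

By continuity of \v Cech cohomology, every class in $H^*(X;\R)$ is the
pullback of a closed form on a neighbourhood of some $\iota(X)$, and $T$
defines a functional $[T]$ on $H^n(X;\R)$. If $X=M$ is a closed connected
oriented topological $n$-manifold, then $[T]=\kappa[M]$. We call $\kappa$ the
\emph{degree} of the module. By (T2) it is the index pairing with the
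pullback of the Bott class under a map $M\to S^n$ of degree one. If $M$ is
smooth and $\cB=C^\infty(M)$, then $T$ is $\kappa$ times integration over $M$.

\subsection{Energy measures}
Fix a Dixmier trace $\Tr_\omega$. Then
$\|Y\|_\omega=(\Tr_\omega|Y|^n)^{1/n}$ is a seminorm on $\cL^{n,\infty}$,
and $\|aYb\|_\omega\leq\|a\|\,\|Y\|_\omega\|b\|$. The operator $[F,f]$ need not
commute with $\cB$, even to leading order, and we shall discard the part
which does not. Let $\cP$ be the convex hull of the maps $Y\mapsto uYu^*$,
with $u\in\cB$ unitary. It is a commutative semigroup of contractions, so
$$
\|Y\|_0=\inf_{P\in\cP}\|PY\|_\omega
$$
is a seminorm, and one $P$ can be chosen nearly optimal for finitely many
$Y$ at once. Ces\`aro averages show that $\|Y-uYu^*\|_0=0$. Since $\cB$ is
spanned by unitaries and $Y-PY$ is a sum of commutators, $\|Y\|_0$ is the
$\|\cdot\|_\omega$-distance from $Y$ to the span of $[\cB,\cL^{n,\infty}]$.
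We write $Y\equiv Y'$ when $\|Y-Y'\|_0=0$.

\begin{lem}
For each $Y\in\cL^{n,\infty}$ there is a unique finite measure $\mu_Y$ on
$X$ such that $\|hY\|_0^n=\int|h|^nd\mu_Y$ for all $h\in C(X)$.
\end{lem}

\proof
The seminorm $p(h)=\|hY\|_0$ satisfies $p(gh)\leq\|g\|_\infty p(h)$. If
$|h_1|\leq|h_2|$, then $h_1$ is the uniform limit of
$h_2\cdot h_1\bar h_2/(|h_2|^2+\ve)$, so $p(h_1)\leq p(h_2)$.

Suppose that $h_1,h_2$ have disjoint supports. Choose $\chi_i\in\cB$ with
disjoint supports and $\chi_ih_i=h_i$. Then $h_iY\equiv Y_i:=h_iY\chi_i$. For
each $P$, the operators $PY_1$ and $PY_2$ have orthogonal ranges and
orthogonal initial spaces, so that
$|PY_1+PY_2|^n=|PY_1|^n+|PY_2|^n$. Therefore
$p(h_1+h_2)^n=p(h_1)^n+p(h_2)^n$.

It follows that the separated completion of $C(X,\R)$ is a Banach lattice
in which the $n$-th power of the norm is additive on disjoint elements. Such
a lattice is order isometric to a space $L^n(m)$ \cite[Thm.~1.b.2]{LT}.
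After a change of density, the map $j:C(X,\R)\to L^n(m)$ sends $1$ to $1$.
It is then a unital lattice homomorphism into $L^\infty(m)$, hence
multiplicative, and $\mu_Y(h)=\int j(h)\,dm$ is the required measure.
\endproof

Clearly $\mu_{hY}=|h|^n\mu_Y$. Approximating indicator functions, we see
that $Y\mapsto\mu_Y(A)^{1/n}$ is a seminorm for each Borel set $A$. So the
$n$-th roots of the densities of these measures satisfy the triangle
inequality almost everywhere.

Put $\mu_f=\mu_{[F,f]}$, and choose $\ve_j>0$ such that
$\mu=\sum\ve_j\mu_{x_j}$ is finite. If $f=G(x_1,\ldots,x_N)$, then
$$
[F,f]\equiv\sum_j(\partial_jG)(x_1,\ldots,x_N)\,[F,x_j].
$$
This holds for polynomials by the Leibniz rule, and in general by
continuity. Let $\bE$ be the space of finitely supported real sequences,
and let $\nabla f:X\to\bE$ be the gradient of $G$. The densities of the
measures $\mu_{\sum\xi_jx_j}$, for rational $\xi$, define for almost every
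$x$ a seminorm $N_x$ on $\bE$. The triangle inequality and approximation of
$\nabla f$ by rational vectors give
\begin{equation}\label{finsler}
\mu_f=N_x(\nabla f(x))^n\,\mu\qquad(f\in\cB\hbox{ real}).
\end{equation}
These measures are local: if $f=0$ on an open set $O$ and $h\in\cB_O$, then
$h^2[F,f]=-h[F,h]f\equiv0$, so $\mu_f(O)=0$.

\begin{prop}\label{invariance}
Let $\phi:U\to V$ be a local symmetry, and write $f'=f\circ\phi$. For
$f,f_j\in\cB_V$ one has $\phi_*\mu_{f'}=\mu_f$ and
$T(f_0'\,df_1'\cdots df_n')=T(f_0\,df_1\cdots df_n)$.
\end{prop}

\proof
Let $h\in\cB_V$. Choose $k\in\cB_V$ with $0\leq k\leq1$ and $kh=h$, and take
$v$ as in \eqref{implement}. Let $k_1\in\cB_V$ equal $1$ on the support of
$k$, so that $v=vk_1'$. For $b\in\cB$ write $k_1'b=b_1'$ with $b_1\in\cB_V$.
Then $vb=b_1v$ and $bv^*=v^*b_1$. Hence $Y\mapsto vYv^*$ maps commutators
with $\cB$ to commutators with $\cB$, and is a contraction for
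$\|\cdot\|_0$. Taking the commutator of $vf'=fv$ with $F$ gives
$$
v\,[F,f']\,v^*=[F,f]\,k^2+\big[f,\,[F,v]v^*\big].
$$
Thus $vh'[F,f']v^*\equiv h[F,f]$, and
$\|h[F,f]\|_0\leq\|h'[F,f']\|_0$. By symmetry equality holds, which proves
the first claim.

For the second, take $k=1$ on the supports of the $f_j$. Then $v^*v$ acts
as a unit on the algebra generated by the $f_j'$, and $vf_j'v^*=f_j$. The
usual homotopy for inner automorphisms,
$$
a_0\otimes\cdots\otimes a_n\mapsto\sum_i(-1)^i\,a_0v^*\otimes va_1v^*
\otimes\cdots\otimes va_iv^*\otimes v\otimes a_{i+1}\otimes\cdots\otimes a_n ,
$$
shows that the two antisymmetrized Hochschild cycles are homologous in
$\cA_F$. So $\tau$ takes the same value on them.
\endproof

\subsection{The mass estimate}
The next proposition takes the place of the local formula for the
Hochschild class of the Chern character. It is obtained by evaluating $\tau$
on rapidly oscillating functions.

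\begin{prop}\label{mass}
There is a measurable family of alternating $n$-linear forms $T_x$ on $\bE$
such that, for real $f_j\in\cB$,
$$
T(f_0\,df_1\cdots df_n)=\int f_0\,T_x(\nabla f_1,\ldots,\nabla f_n)\,d\mu,
\qquad |T_x(\xi_1,\ldots,\xi_n)|\leq C_n\prod_jN_x(\xi_j).
$$
\end{prop}

\proof
Let $h\in\cB$ with $0\leq h\leq1$. Put $f_0=-(f_1+\cdots+f_n)$, and
$a_j=he^{itf_j}$ for $t\geq1$. By the chain rule,
$$
T(a_0\,da_1\cdots da_n)=(it)^n\,I+O(t^{n-1}),\qquad
I=T(h^{n+1}df_1\cdots df_n).
$$
By H\"older's inequality the left side is at most
$C_n\sum_j\|[F,a_j]\|_{n+1}^{n+1}$ in absolute value.

Fix $P\in\cP$ and put $F'=PF$. Then $\|F'\|\leq1$ and
$F-F'\in\cL^{n+1}$. Hence $[F,a_j]$ differs from $Z_j=h[F',e^{itf_j}]$ by an
operator bounded in $\cL^{n+1}$ uniformly in $t$. We have $\|Z_j\|\leq2$.
By \eqref{duhamel} for $F'$, the singular values of $Z_j$ are weakly
majorized by those of $tY_j$, where $Y_j=P(h[F,f_j])$. Let $\psi(s)=s^{n+1}$
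on $[0,2]$, continued by its tangent line for $s\geq2$. Since $\psi$ is
convex and increasing, $\|Z_j\|_{n+1}^{n+1}\leq\sum_k\psi(ts_k(Y_j))$.
Therefore
\begin{equation}\label{scale}
|I|\leq C_n\,t^{-n}\sum_{j,k}\psi(t\,s_k(Y_j))+O(t^{-1}).
\end{equation}
We integrate this against $dt/t$ over $[1,N^{1/n}]$. Because $n>1$ and
$\psi(s)\leq s^{n+1}$,
$$
\int_1^{N^{1/n}}t^{-n}\psi(ts)\,\frac{dt}t
=s^n\int_s^{N^{1/n}s}\frac{\psi(r)}{r^{n+1}}\,dr
\leq\min\big(C_ns^n,\ N^{1/n}s^{n+1}\big).
$$
Use the first bound for $k\leq N$ and the second for $k>N$. The terms with
$k>N$ add up to $O(1)$, and we obtain
$$
|I|\log N\leq C_n\sum_j\sum_{k\leq N}s_k(Y_j)^n+O(1).
$$
Hence $|I|\leq C_n\sum_j\|Y_j\|_\omega^n$. Taking the infimum over $P$ gives
$|I|\leq C_n\int h^nd\lambda$, where $\lambda=\mu_{f_1}+\cdots+\mu_{f_n}$.

So $|T(g\,df_1\cdots df_n)|\leq C_n\int g^{n/(n+1)}d\lambda$ for all
$g\in\cB$ with $0<g\leq1$. This functional of $g$ is therefore a complex
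measure. Approximating indicator functions, we see that it is dominated by
$C_n\lambda$. Its densities for the coordinate functions define $T_x$, and
\eqref{finsler} gives $|T_x(\xi_1,\ldots,\xi_n)|\leq C_n\sum N_x(\xi_j)^n$.
Rescaling the $\xi_j$ separately turns the sum into the product.
\endproof

\subsection{Slices}
For real $f=(f_1,\ldots,f_n)\in\cB^n$, let $T_f$ denote the measure
$h\mapsto T(h\,df_1\cdots df_n)$.

\begin{prop}\label{slices}
One has $T_f=\int_{\R^n}m_y\,dy$, where $m_y$ is a finite integer
combination of Dirac masses at points of $f^{-1}(y)$.
\end{prop}

\proof
For $h\in\cB$, the current $f_*(hT)$ on $\R^n$ and its boundary have finite
mass. So it is given by a function of bounded variation. It follows that
$f_*|T_f|$ is absolutely continuous, and $T_f$ disintegrates as
$\int m_y\,dy$ with complex measures $m_y$ on the fibres. Choose a smooth map
$\beta:\R^n\to S^n$ of degree one, constant outside a ball, and put
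$\beta^{t,y}=\beta(t(f-y))\in\cB^{n+1}$. By Lebesgue's differentiation
theorem, for almost every $y$,
\begin{equation}\label{lebesgue}
m_y(h)=\lim_{t\to\infty}T\big(h\,(\beta^{t,y})^*\Omega_0\big)
\end{equation}
for all $h$ in a countable subset of $\cB$ which is dense in $C(X)$.

Fix $p\in(n,n+1)$. By \eqref{duhamel},
$s_k([F,e^{i\xi\cdot f}])\leq\min(2,C|\xi|k^{-1/n})$, whence
$\|[F,e^{i\xi\cdot f}]\|_p^p\leq C|\xi|^n$. Since $p\geq2$, the Fourier
transform is bounded from $L^{p'}(\R^n,\cL^p)$ to $L^p(\R^n,\cL^p)$, by
interpolation between Plancherel's theorem for $\cL^2$ and the $L^1$ estimate
for the operator norm. For $g\in C_c^\infty(\R^n)$ this yields
$$
\int\|[F,g(t(f-y))]\|_p^p\,dy\leq C\,t^{-n}
\Big(\int|\hat g(\xi)|^{p'}\,\|[F,e^{it\xi\cdot f}]\|_p^{p'}d\xi\Big)^{p/p'}
\leq C .
$$
By Fatou's lemma, for almost every $y$ there is a sequence $t_k\to\infty$
along which the $[F,\beta_j^{t_k,y}]$ are bounded in $\cL^p$. Fix such a $y$
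which satisfies \eqref{lebesgue} and is not a joint eigenvalue of $f$.

Pass to the ultrapower of $\fH$ along a free ultrafilter. The sequences
$(\beta_j^{t_k,y})_k$ define commuting self-adjoint operators $S_j$ with
$\sum S_j^2=1$, and Schmidt decompositions show that $[F,S_j]\in\cL^p$. The
operators whose traces occur in \eqref{lebesgue} are bounded in
$\cL^{p/(n+1)}$, and $p/(n+1)<1$. Their singular values thus have a common
summable bound, so the traces converge along the ultrafilter to the traces
of the limit operators.

On the subspace $\fH$ of constant sequences the $S_j$ are scalars, since
$\beta^{t,y}\to\beta(\infty)$ strongly. This subspace contributes nothing.
On its orthogonal complement $\fH'$ all compact operators of $\fH$ act by
zero, so there $C(X)$ commutes with $F$, as well as with $\gamma$ and the
$S_j$. We conclude that
$$
m_y(h)=\Tr_{\fH'}(h\,\Theta),
$$
where $\Theta$ is the trace class operator whose trace computes
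$T(\Omega_0)$ for the module $(\fH',F,S_0,\ldots,S_n)$ over $S^n$. For a
Borel set $A\subset X$, let $Q(A)$ be the corresponding spectral projection
of $C(X)$ in $\fH'$. Its range is again a module over $S^n$, so
$m_y(A)=\Tr(Q(A)\Theta)$ is an integer by (T2). A finite integer-valued Borel
measure on $X$ is a finite combination of Dirac masses.
\endproof

\section{The conformal structure}

We can now assemble the geometry of an arbitrary module.

\begin{thm}\label{main}
Let $T$ be the current of an $n$-dimensional module over $X$, $n\geq2$.
There exist a finite measure $\vol$ on $X$, a measurable field of oriented
Euclidean spaces $\cT_x^*$ of dimension $n$, and a differential $d$ from
real elements of $\cB$ to sections of $\cT^*$, which obeys the chain rule
and whose values span the fibres, with the following properties.
\begin{itemize}
\item[(1)] $T(f_0\,df_1\cdots df_n)=\int f_0\det(df_1,\ldots,df_n)\,d\vol$,
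and every $\iota_*T$ is a rectifiable cycle with integer multiplicities.
\item[(2)] $\int|df|^nd\vol\leq C_n\Tr_\omega|[F,f]|^n$.
\item[(3)] Every local symmetry $\phi$ is conformal. That is,
$\phi^*\vol=J_\phi\vol$ with $J_\phi>0$, and at almost every $x$ the map
$df\mapsto d(f\circ\phi)$ is $J_\phi(x)^{1/n}$ times an orientation
preserving isometry $\cT^*_{\phi(x)}\to\cT^*_x$.
\end{itemize}
\end{thm}

\proof
By Propositions \ref{mass} and \ref{slices}, each $\iota_*T$ is a real closed
current of finite mass, and its slices by almost all coordinate planes of
codimension $n$ are finite sums of point masses. By the rectifiable slices
theorem \cite{Wh}, such a current is rectifiable. Its multiplicities are
integers because those of the slices are.

Take $\iota=(x_1,\ldots,x_N)$. The orienting $n$-vector of $\iota_*T$ is
simple. So the conditional expectation of $T_x|_{\R^N}$ given $\iota$
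satisfies the Pl\"ucker relations. By martingale convergence as
$N\to\infty$, so does $T_x$. Thus on $R=\{x:T_x\neq0\}$ the kernel of $T_x$
has codimension $n$. We set $\cT_x^*=\bE/\ker T_x$, oriented by $T_x$, and
let $df(x)$ be the class of $\nabla f(x)$.

By Proposition \ref{mass}, the quotient of $N_x$ is a norm $\bar N_x$ on
$\cT^*_x$. The ellipsoid of least volume containing its unit ball defines
a Euclidean norm, measurable in $x$, with
$|\cdot|\leq\bar N_x\leq\sqrt n\,|\cdot|$. Put
$\vol=T_x(e_1,\ldots,e_n)\,\mu|_R$, where $(e_i)$ is a positive orthonormal
basis. Then (1) holds. Moreover $\vol\leq C_n\mu$, which gives (2) by
\eqref{finsler}.

Let $\phi:U\to V$ be a local symmetry. By locality, the measures $\mu_f$ with
$f\in\cB_V$ generate the measure class of $\mu|_V$. So Proposition
\ref{invariance} gives $\phi^*\mu=J\mu$ with $J>0$. Take $\chi\in\cB_V$ equal
to $1$ on an open set $V_0$. For $x\in\phi^{-1}V_0$, let $L_x:\bE\to\bE$ send
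the $j$-th basis vector to $\nabla((\chi x_j)\circ\phi)(x)$. By the same
proposition, almost everywhere,
$$
N_x\circ L_x=J(x)^{1/n}N_{\phi(x)},\qquad L_x^*T_x=J(x)\,T_{\phi(x)} .
$$
If $\phi(x)\in R$, the second identity shows that $x\in R$ and that $L_x$
induces an orientation preserving isomorphism
$\cT^*_{\phi(x)}\to\cT^*_x$. It sends $df$ to $d(f\circ\phi)$. By the first
identity its norm for $\bar N$ is at most $J(x)^{1/n}$. The same argument for
$\phi^{-1}$ bounds the norm of its inverse by $J(x)^{-1/n}$. It is therefore
$J(x)^{1/n}$ times an isometry for $\bar N$, and hence also for the Euclidean
norms. The second identity now gives $\phi^*\vol=J\vol$.
\endproof

Consider next a foliation of codimension $n$, with a complete transversal
$M$ and \'etale holonomy groupoid $G$. A Fredholm module over the
convolution algebra $C_c^\infty(G)$ with commutators in $\cL^{n,\infty}$
defines a module over the one-point compactification of $M$, with
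$\cB=C_c^\infty(M)+\C$. The holonomy maps given by open bisections are local
symmetries. Being closed and of top degree, $T$ is locally a multiple of
integration over $M$. We say that the degree is nonzero if $T$ vanishes on
no component.

\begin{cor}\label{foliation}
If $C_c^\infty(G)$ has a Fredholm module of nonzero degree with commutators
in $\cL^{n,\infty}$, $n\geq2$, then the holonomy preserves the conformal
class of a measurable Riemannian metric $g$ on $M$ such that
$\int|df|_g^n\,d\vol_g<\infty$ for all $f\in C_c^\infty(M)$. The same holds
for crossed products $C_c^\infty(M)\rtimes\Gamma$ by groups of
diffeomorphisms.
\end{cor}

\proof
By (1), the measure $\vol$ is equivalent to Lebesgue measure,
$\cT^*=T^*M$, and $\vol$ is a locally constant multiple of the Riemannian
volume. Now apply (2) and (3).
\endproof

There is no conflict with the hypoelliptic triples of \cite{CM95}, which
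exist for all foliations. They live on a bundle of metrics, and their
summability degree exceeds its dimension.

\section{Actions on closed manifolds}

The absence of an invariant measure will be used in the following standard
form.

\begin{lem}\label{escape}
Let $\Gamma$ act nonsingularly on a finite measure space $(E,\nu)$, with no
absolutely continuous invariant probability measure. Put
$\rho_\phi=d\phi^*\nu/d\nu$. There are $\phi_k\in\Gamma$ such that
$\int\rho_{\phi_k}^s\,d\nu\to0$ for all $s\in(0,1)$.
\end{lem}

\proof
The functions $\rho_\phi^{1/2}$ form an orbit of the natural unitary
representation in $L^2(\nu)$. The element of least norm in their closed
convex hull is invariant. Its square is an invariant density, so it is
zero. Hence $\inf_\phi\int\rho_\phi^{1/2}d\nu=0$. Finally,
$\int\rho_\phi^s\,d\nu$ is log-convex in $s$ and equals $\nu(E)$ at $s=0,1$.
\endproof

\begin{thm}\label{sphere}
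Let $M$ be a closed connected oriented topological manifold of dimension
$n\geq2$. Suppose that there is an $n$-dimensional module of nonzero degree
over $(M,\Gamma)$.
\begin{itemize}
\item[(1)] If $\Gamma$ preserves no probability measure, then $M$ is a
rational homology sphere.
\item[(2)] If $M$ is smooth and $\cB=C^\infty(M)$, then either $M$ is
homeomorphic to $S^n$, or $\Gamma$ preserves a measurable Riemannian metric
of finite volume. In the latter case $L^\infty(M)\rtimes\Gamma$ is a finite
von Neumann algebra.
\end{itemize}
\end{thm}

\proof
(1) Represent a basis of $H^*(M;\R)$ by closed forms in $x_1,\ldots,x_N$,
and put $\nu=(1+\sum_{i\leq N}|dx_i|^n)\vol$. Let $\alpha,\beta$ be two of
these forms, of degrees $j$ and $n-j$, with $0<j<n$. Theorem \ref{main} gives
$$
|\kappa\,\langle\phi^*[\alpha]\cup[\beta],[M]\rangle|
=|T(\phi^*\alpha\wedge\beta)|\leq C\int\rho_\phi^{j/n}d\nu .
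$$
By Lemma \ref{escape} and Poincar\'e duality, $\phi_k^*\to0$ on $H^j(M;\R)$
for all such $j$. But $\Gamma$ preserves $[T]=\kappa[M]$, and hence the
nondegenerate cup product pairing. So these groups vanish.
\smallskip

(2) Embed $M$ in $\R^N$, with induced metric $g_0$ and volume $m$.
Normalize the metric $g$ of Corollary \ref{foliation} to have volume $m$, and
put $K=\sup_\xi(|\xi|_g/|\xi|_{g_0})^n$. Then $\nu=Km$ is finite. For a
$j$-covector $\alpha$ we have $|\alpha|_g\leq K^{j/n}|\alpha|_{g_0}$. By
duality with $(n-j)$-covectors, $|\alpha|_{g_0}\leq K^{1-j/n}|\alpha|_g$.
Since $\phi\in\Gamma$ is conformal for $g$, it follows that
$\|\Lambda^jD\phi\|\leq\rho_\phi^{j/n}K$, the norm being that of $g_0$. Thus,
for every Borel set $A$,
\begin{equation}\label{minors}
\int_A\|\Lambda^jD\phi\|\,dm\leq\int_A\rho_\phi^{j/n}d\nu
\leq\nu(M)^{j/n}\,\nu(A)^{1-j/n}.
\end{equation}
In particular $\Gamma$ is bounded in $W^{1,1}(M,\R^N)$, with
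equi-integrable derivatives.

Let $E$ be the largest invariant set, modulo null sets, which carries an
invariant probability measure $\lambda$ equivalent to $m|_E$. We take $E$
empty if there is none. If $E=M$, the metric conformal to $g$ with volume
$\lambda$ is invariant, and we are done. Otherwise Lemma \ref{escape} and
\eqref{minors} give $\phi_k\in\Gamma$ with
\begin{equation}\label{collapse}
\int_{M\setminus E}\|\Lambda^jD\phi_k\|\,dm\to0\qquad(0<j<n).
\end{equation}

We claim that $E$ is then null. Suppose not. Passing to a subsequence, we
may assume that $\phi_k^{-1}$ converges in measure. Put
$\psi_l=\phi_l^{-1}\phi_{k(l)}$, where $k(l)\geq l$ is so large that
$\int_{M\setminus E}\|D\psi_l\|\,dm\to0$. By invariance of $\lambda$,
$$
\int_E|\psi_l-\id|\,d\lambda=\int_E|\phi_l^{-1}-\phi_{k(l)}^{-1}|\,d\lambda\to0 .
$$
A subsequence of $\psi_l$ converges weakly in $W^{1,1}$ to a map $\psi$ with
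$\psi=\id$ on $E$ and $D\psi=0$ off $E$. For each coordinate $z_i$ of $\R^N$
we therefore have $d\psi_i=1_E\,dz_i$, so $d1_E\wedge dz_i=0$ as a current.
As $n\geq2$, this forces $d1_E=0$, contradicting the connectedness of $M$.

So \eqref{collapse} holds over all of $M$. Let $c:S^j\to M$ be smooth, with
$0<j<n$. Put $c_s=r(c+s)$, where $r$ is the tubular retraction and $s$ ranges
over a small closed ball of $\R^N$. The map $(s,z)\mapsto c_s(z)$ is a
submersion. Hence the average over $s$ of the $j$-dimensional volume of
$\phi_k\circ c_s$ is at most $C\int\|\Lambda^jD\phi_k\|\,dm$, which tends to
$0$. Short loops are contractible, and integral cycles of sufficiently small
mass in $M$ are boundaries \cite[4.4.2]{Fed}. As $\phi_k$ is a
diffeomorphism, we conclude that $\pi_1(M)=0$ and that the Hurewicz map is
zero in degrees $1<j<n$. By the Hurewicz theorem $M$ is a homotopy sphere. It
is homeomorphic to $S^n$ by the solution of the Poincar\'e conjecture.
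\endproof

Part (1) applies to the example of \S\ref{torus}, since a cocompact Fuchsian
group preserves no probability measure on the circle.

\section{Boundaries of hyperbolic groups}

In this section $\Gamma$ is a non-elementary hyperbolic group, and we are
given an $n$-dimensional module over $(X,\Gamma)$, where $X=\partial\Gamma$.
We shall construct conformal charts from $X$ onto round spheres. Null sets
and $L^p$ spaces on $X$ refer to $\vol$. We extend $T$ to integrable
$n$-forms by Theorem \ref{main}(1), and call $\int|db|^nd\vol$ the
\emph{energy} of $b$.

\subsection{Sobolev functions}
Let $\cW$ be the algebra of bounded real functions $b$ for which there is a
uniformly bounded sequence $b_k\in\cB$ such that $b_k\to b$ in measure and
$db_k$ converges in $L^n$. The limit $db$ is determined by $b$, because
\begin{equation}\label{parts}
T(h\,db\,df_2\cdots df_n)=-T(b\,dh\,df_2\cdots df_n)\qquad(h,f_j\in\cB).
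\end{equation}
The chain rule and the vanishing of $T$ on exact forms extend to $\cW$ by
approximation, and $\Gamma$ acts on $\cW$. Also $db=0$ almost everywhere on
each level set $\{b=t\}$. To see this, apply \eqref{parts} to $G(b)$, letting
$G\to0$ uniformly and $G'\to1_{\{t\}}$ boundedly.

\begin{lem}\label{rellich}
A uniformly bounded real sequence $b_k\in\cB$ of bounded energy has a
subsequence converging in measure to some $b\in\cW$, with $db_k\to db$ weakly
in $L^n$. Given $n$ sequences $b^i_k\to b^i$ which converge in this sense,
$$
T(h\,db_k^1\cdots db_k^n)\to T(h\,db^1\cdots db^n)\qquad\forall h\in\cB .
$$
\end{lem}

\proof
Let $f$ be a system of $n$ of the coordinates, and let $h\in\cB$. The currents
$f_*(hb_kT)$ are given by the functions $y\mapsto m_y(hb_k)$, which are
bounded in $BV(\R^n)$ and have a common compact support. Along a subsequence
they converge almost everywhere, for all $f$ and for a countable dense set of
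$h$. Since $m_y$ has finite support, $b_k$ converges at each atom of $m_y$ for
almost every $y$, that is, $|T_f|$-almost everywhere. These measures generate
the class of $\vol$, so $b_k$ converges almost everywhere. Weak compactness
and Mazur's lemma complete the proof of the first claim.

We show by induction on $j$ that the second claim holds for the forms
$h\,db_k^1\cdots db_k^j\,df_{j+1}\cdots df_n$. For $j<n$ this means that
$db_k^1\cdots db_k^j$ converges weakly in $L^{n/j}$, and the case $j=1$ is
known. For the inductive step, move $d$ from $b_k^1$ to $h$. Then
$db_k^2\cdots db_k^j$ converges weakly, while
$b_k^1\,dh\,df_{j+1}\cdots df_n$ converges strongly in the dual space.
\endproof

\subsection{Charts}
Let $\vs$ be the Riemannian measure of $S^n\subset\R^{n+1}$. For
$w\in\cW^{n+1}$ with $|w|\leq1$, let $\|dw\|$ be the operator norm, and let
$J(w)$ be the coefficient of the $n$-form $w^*\Omega$. Then
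$|J(w)|\leq\|dw\|^n$. Almost everywhere on $\{|w|=1\}$ the map $dw$ is tangent
to $S^n$, and there $J(w)=\|dw\|^n$ means that $dw$ is zero or an orientation
preserving similarity.

\begin{defn}
A {\rm chart} of multiplicity $\theta\in\{1,2,\ldots\}$ is such a $w$ which,
up to null sets, maps $E_w=\{dw\neq0\}$ injectively into $S^n$, and satisfies
$$
J(w)=\|dw\|^n,\qquad w_*(J(w)\vol)=\theta\vs .
$$
\end{defn}

If $w$ is a chart and $\phi\in\Gamma$, then $w\circ\phi^{-1}$ is a chart, with
set $\phi E_w$. Let $u:S^n\to E_w$ be the inverse of $w$. For $b\in\cW$ and
a smooth $(n-1)$-form $\eta$ we have
$$
\theta\int_{S^n}(b\circ u)\,d\eta=T(b\,w^*d\eta)=-T(db\wedge w^*\eta)
=-\theta\int_{S^n}(db\circ dw^{-1})\wedge\eta ,
$$
because $w^*\eta=0$ off $E_w$. Hence $b\circ u\in W^{1,n}(S^n)$, with
derivative $db\circ dw^{-1}$, and
\begin{equation}\label{pull}
\theta\int|d(b\circ u)|^nd\vs=\int_{E_w}|db|^nd\vol,\qquad
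1_{E_w}T=\theta\,u_*[S^n].
\end{equation}
In particular $1_{E_w}T$ is a closed current.

We recall Liouville's theorem in the following form. A map
$\Phi\in W^{1,n}(S^n,S^n)$ has an integer degree
$\int J(\Phi)\,d\vs/\vs(S^n)$ \cite{BN}. If this degree is $1$ and
$J(\Phi)=\|d\Phi\|^n$ almost everywhere, then $\Phi$ is a M\"obius
transformation (see \cite{LZ}).

\begin{lem}\label{liouville}
If $w,w'$ are charts and $E_w\cap E_{w'}$ is not null, then $E_w=E_{w'}$, the
multiplicities agree, and $w'=\Phi\circ w$ on $E_w$ for a M\"obius
transformation $\Phi$.
\end{lem}

\proof
We may assume $\theta'\leq\theta$. The map $\Phi=w'\circ u$ lies in
$W^{1,n}(S^n,\R^{n+1})$. On $w(E_w\cap E_{w'})$ it has values in $S^n$ and its
derivative is an orientation preserving similarity. Elsewhere its derivative
is zero. If a smooth function $G$ vanishes near $S^n$, then $G(\Phi)$ is
therefore constant, and the constant is $0$. So $\Phi$ has values in $S^n$.
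Next,
$$
0<\int J(\Phi)\,d\vs=\frac1\theta\int_{E_w\cap E_{w'}}J(w')\,d\vol
\leq\frac{\theta'}\theta\,\vs(S^n).
$$
Thus $\Phi$ has degree $1$, $\theta=\theta'$, and $E_{w'}\subset E_w$. By
Liouville's theorem $\Phi$ is M\"obius. Its derivative vanishes nowhere, so
$E_w\subset E_{w'}$.
\endproof

\subsection{Existence of charts}
We shall use the group to spread out measures, as Hersch \cite{He} used the
M\"obius group. Given $\iota\in\cB^N$ and a probability measure $m$ on $X$, put
$\Var(m)=\iint|\iota(x)-\iota(x')|^2dm(x)\,dm(x')$.

\begin{lem}\label{spread}
One can choose $\iota$ so that every non-atomic probability measure $m$ on
$X$ has a translate with $\Var(\phi_*m)\geq1/3$.
\end{lem}

\proof
Let $d$ be a visual metric \cite{GH}. There is $c>0$ with the following
property: for each ball $B$ of radius $r\leq2\,{\rm diam}\,X$, some
$\phi\in\Gamma$ satisfies
$$
d(\phi y,\phi z)\geq4c\,\min(1,d(y,z)/r)\qquad\forall y\in B,\ z\in X .
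$$
Indeed, write $d\asymp e^{-\ve(\cdot|\cdot)}$. Let $\phi^{-1}$ lie on the
geodesic ray to the centre of $B$, at a distance $t$ with $e^{-\ve t}\asymp r$.
Then $(\phi y|\phi z)=\max(0,(y|z)-t)+O(1)$.

Let $r>0$ be the infimum of the radii of closed balls of $m$-measure at least
$2/3$. Apply the above to such a ball $B$ of radius $2r$. Suppose that a set
$A$ of diameter at most $c$ had $\phi_*m(A)\geq2/3$. Then $\phi^{-1}A$ would
meet $B$, and so would lie in a ball of radius $r/2$, which is impossible. It
now suffices to choose $\iota$ with $|\iota(x)-\iota(x')|\geq1$ whenever
$d(x,x')\geq c/2$.
\endproof

\begin{prop}\label{existence}
Every $\Gamma$-invariant Borel set $R'\subset X$ of positive volume contains
$E_w$ for some chart $w$.
\end{prop}

\proof
\emph{Step 1: approximate charts.} We find an integer $\theta\geq1$, maps
$w_k\in\cB^{n+1}$ with $|w_k|\leq1$, and compact sets $S_k\subset R'$ mapped
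injectively into $S^n$ by $w_k$, such that
\begin{gather}
(w_k)_*\big(1_{S_k}J(w_k)\vol\big)=\theta\,1_{w_k(S_k)}\vs,\qquad
\vs(S^n\setminus w_k(S_k))\to0,\label{approx1}\\
\int_{S_k}\big(\|dw_k\|^n-J(w_k)\big)d\vol+
\int_{X\setminus S_k}\|dw_k\|^nd\vol\to0 .\label{approx2}
\end{gather}

By Proposition \ref{slices} and the Lusin--Novikov selection theorem, there
are $f^0\in\cB^n$, an integer $\theta\geq1$ and a Borel set $S\subset R'$ of
positive volume, such that $f^0$ is injective on $S$, $\det df^0>0$ there, and
$f^0_*(1_ST_{f^0})=\theta\,1_{f^0(S)}dy$. Let $0<\ve<1$. The Gram matrix of
$df^0$ is nearly constant on some compact $S'\subset S$ of positive volume.
After a linear change $f$ of $f^0$, we therefore have
$$
\|df\|^n\leq(1+\ve)\det df\ \hbox{ on }S',\qquad
f_*(1_{S'}T_f)=\theta\,1_{f(S')}\,dy .
$$

Let $\beta_0:\R^n\to S^n\setminus\{q\}$ be an orientation preserving inverse
stereographic projection. Put $\beta=q+\zeta(\cdot/L)(\beta_0-q)$, where
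$\zeta$ is a cutoff equal to $1$ on the unit ball and to $0$ outside the ball
of radius $2$. For large $L$ we have $\|d\beta\|\leq C$,
$\int_{|z|>L}\|d\beta\|^n\leq\ve$ and $\vs(\beta_0\{|z|>L\})\leq\ve$.

By regularity of measures, choose $\chi\in\cB$ with $0\leq\chi\leq1$, equal to
$1$ near $S'$, such that the measure
$\lambda=f_*(1_{X\setminus S'}\,\chi\|df\|^n\vol)$ has total mass less than
$\ve L^{-n}|f(S')|$. There is then a density point $y$ of $f(S')$ which is not
an atom of $f_*\vol$, and at which the Lebesgue derivative of $\lambda$ is
less than $\ve L^{-n}$. For small $r$ put
$$
w=q+\chi\cdot\Big(\beta\Big(\frac{f-y}r\Big)-q\Big),\qquad
S''=S'\cap\{|f-y|\leq Lr\}.
$$
On $S''$ the map $w$ is injective and $\|dw\|^n\leq(1+\ve)J(w)$. The identity
in \eqref{approx1} holds, and $w(S'')$ misses a set of measure at most $2\ve$.
The energy of $w$ on $S'\setminus S''$ is at most $2\theta\ve$. Its energy on
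$X\setminus S'$ is at most
$$
C\,r^{-n}\lambda\{|z-y|\leq2Lr\}+C\int_{|f-y|\leq2Lr}|d\chi|^nd\vol,
$$
which is at most $C\ve$ for small $r$. Letting $\ve\to0$ gives the required
sequence.

By Theorem \ref{main}(3), the properties \eqref{approx1} and \eqref{approx2}
persist when $(w_k,S_k)$ is translated by an arbitrary element of $\Gamma$.
By Lemma \ref{spread} we may thus assume that the normalized measures
$1_{S_k}J(w_k)\vol$ have variance at least $1/3$.
\smallskip

\emph{Step 2: limits in both directions.} By Lemma \ref{rellich} we may assume
that $w_k\to w\in\cW^{n+1}$ in measure and $dw_k\to dw$ weakly. By
\eqref{approx2}, $dw=0$ off $R'$. If $G$ vanishes near $S^n$, the energy of
$G(w_k)$ tends to $0$. Hence $dw=0$ also on $\{|w|<1\}$.

Let $u_k$ be the inverse of $w_k|_{S_k}$, extended by a constant to all of
$S^n$. Let $\pi$ be the radial projection onto $S^n$, and let $\zeta$ now be a
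cutoff on $\R^{n+1}$, equal to $1$ near $S^n$ and to $0$ near the origin. For
$b\in\cB$, the currents $(\pi\circ w_k)_*(b\,\zeta(w_k)T)$ on $S^n$ and their
boundaries have bounded mass, by H\"older's inequality. So they are given by
functions bounded in $BV(S^n)$. By \eqref{approx1} and \eqref{approx2}, these
differ from $\theta\,b\circ u_k$ by $o(1)$ in $L^1$. Applying this to the
$x_j$, we may assume that $u_k\to u$ almost everywhere, for a Borel map
$u:S^n\to X$. The normalized measure $u_*\vs$ has variance at least $1/3$, so
$u$ is not essentially constant.
\smallskip

\emph{Step 3: no mass is lost.} Consider the following two measures on
$S^n\times X$:
$$
\alpha=\theta\,(\id,u)_*\vs,\qquad\alpha'=(w,\id)_*(J(w)\vol).
$$
For smooth $G$ and $b\in\cB$, we have
$T(b\,w_k^*(G\Omega))\to\alpha(G\otimes b)$ and
$T(b\,w^*(G\Omega))=\alpha'(G\otimes b)$. Suppose that $\int G\,d\vs=0$. Then
there is a form $\eta$ on $\R^{n+1}$ such that $G\Omega-d\eta$ restricts to
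zero on $S^n$. The pullback of this difference by $w$ is zero, and its
pullback by $w_k$ tends to zero in $L^1$. Also
$T(b\,w_k^*d\eta)\to T(b\,w^*d\eta)$ by Lemma \ref{rellich}. So $\alpha$ and
$\alpha'$ agree on $G\otimes b$. It follows that
$$
\alpha=\alpha'+\vs\times m'
$$
for a finite signed measure $m'$ on $X$.

The measure $\alpha'$ is carried by the graph of $w$, which is null for
$\vs\times|m'|$. Hence $0\leq\vs\times m'\leq\alpha$. But $\alpha$ is carried
by the graph of $u$. If $m'\neq0$, Fubini's theorem would make $u$ essentially
constant. Therefore $\alpha=\alpha'$.

This identity says that $J(w)\geq0$, that $w_*(J(w)\vol)=\theta\vs$, and that
$u\circ w=\id$ almost everywhere on $\{J(w)>0\}$. Finally, by weak lower
semicontinuity,
$$
\int\|dw\|^nd\vol\leq\liminf\int\|dw_k\|^nd\vol=\theta\,\vs(S^n)
=\int J(w)\,d\vol .
$$
So $J(w)=\|dw\|^n$, and $w$ is a chart.
\endproof

\subsection{Kleinian rigidity}
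We can now describe the current completely.

\begin{thm}\label{kleinian}
Let $\Gamma$ be a non-elementary hyperbolic group, and let $T$ be the current
of an $n$-dimensional module over $(\partial\Gamma,\Gamma)$, $n\geq2$. Then
$T$ is a countable, possibly empty, sum
$$
T=\sum_i\theta_i\,(u_i)_*[S^n],
$$
where the $u_i$ are inverses of charts with disjoint sets $E_i$. The group
permutes the $E_i$, with finitely many orbits. The stabilizer $\Gamma_i$ of
$E_i$ acts through the chart by M\"obius transformations, and the resulting
action on $\bH^{n+1}$ is proper and cocompact.
\end{thm}

\proof
Take a maximal family of charts $w_i$ whose sets $E_i$ are disjoint modulo
null sets. It is countable, since $\vol$ is finite. By Lemma \ref{liouville}
the set of any chart is one of the $E_i$, so $\Gamma$ permutes them. By
Proposition \ref{existence} their union has full measure, and \eqref{pull}
gives the formula for $T$. If $\phi E_i=E_j$, then Lemma \ref{liouville} gives
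$\phi\circ u_i=u_j\circ A_\phi$ for a unique M\"obius transformation $A_\phi$.
On $\Gamma_i$ the map $\phi\mapsto A_\phi$ is a homomorphism.

Suppose that $A_{\phi_k}\to A$ for distinct $\phi_k\in\Gamma_i$. Since $\Gamma$
acts on its boundary as a convergence group \cite{Tu94}, a subsequence of
$\phi_k$ converges to a constant off one point. Then $\phi_k\circ u_i$
converges almost everywhere to a constant. It also converges in measure to the
essentially injective map $u_i\circ A$. This contradiction shows that the
action is proper.

Put $v_j=\iota\circ u_j$, with $\iota$ as in Lemma \ref{spread}. For a M\"obius
transformation $A$, let $V_j(A)$ be the variance of the normalized measure
$(u_j\circ A)_*\vs$. By the Poincar\'e inequality and conformal invariance of
the energy, $V_j(A)\leq C\|dv_j\|_{L^n}^2$. By \eqref{pull},
$\sum_j\|dv_j\|_{L^n}^n<\infty$. Hence the set $K_j=\{A:V_j(A)\geq1/3\}$ is
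empty for all but finitely many $j$. Each $K_j$ is relatively compact. Indeed,
if $A_k\to\infty$, then along a subsequence $A_k$ tends to a constant off one
point. So $d(v_j\circ A_k)\to0$ weakly in $L^n$, and $V_j(A_k)\to0$ by
Rellich's theorem.

Given $i$ and $A$, Lemma \ref{spread} provides $\phi$ such that $\phi E_i=E_j$
and $A_\phi A\in K_j$. Thus every orbit meets a fixed finite set of indices.
For each of these $j$ in the orbit of $i$, fix $\phi_j$ with $\phi_jE_i=E_j$.
Writing $\phi=\phi_j\phi'$ with $\phi'\in\Gamma_i$, we get
$A_{\phi'}A\in A_{\phi_j}^{-1}K_j$. So the action of $\Gamma_i$ is cocompact.
\endproof

In particular $T=0$ unless some subgroup of $\Gamma$ acts geometrically, that
is properly and cocompactly by isometries, on $\bH^{n+1}$.

\begin{cor}\label{lattice}
Let $\Gamma$ be a hyperbolic group whose boundary is homeomorphic to $S^n$,
$n\geq2$, and which preserves its orientation. The following are equivalent.
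\begin{itemize}
\item[(1)] $\Gamma$ acts geometrically on $\bH^{n+1}$.
\item[(2)] For some dense invariant $*$-subalgebra
$\cB_0\subset C(\partial\Gamma)$, there is a Lipschitz-regular twisted spectral
triple of nonzero degree over $\cB_0\rtimes\Gamma$ with
$D^{-1}\in\cL^{n,\infty}$.
\item[(3)] There is an $n$-dimensional module of nonzero degree over
$(\partial\Gamma,\Gamma)$.
\end{itemize}
\end{cor}

\proof
The implication (1)$\Rightarrow$(2) is \S\ref{mobius}, and (2)$\Rightarrow$(3)
is the passage to the phase. Assume (3). Each closed current $1_{E_i}T$ has a
homology class $\kappa_i[S^n]$. Evaluating on one form which represents the
generator of $H^n$, we see that $\sum|\kappa_i|<\infty$ and
$\sum\kappa_i=\kappa\neq0$. Since $\kappa_i$ is constant on orbits, some orbit
is finite. So some $\Gamma_i$ has finite index, and $\Gamma$ is quasi-isometric
to $\bH^{n+1}$. For $n\geq2$, a finitely generated group quasi-isometric to
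$\bH^{n+1}$ acts geometrically on it \cite{Su}, \cite{Tu}.
\endproof

For example, cocompact lattices in $SU(m,1)$, $m\geq2$, carry no such triple in
dimension $2m-1$, whatever the dense subalgebra. For $n=2$ the corollary
restates Cannon's conjecture \cite{CaS} as the existence of a two-dimensional
twisted spectral triple. It does not prove that conjecture.

\section{Further questions}

We end with three questions which the above arguments leave open.

\subsection{The distortion}
The conformal structure of Corollary \ref{foliation} has only locally
integrable distortion. Conversely, in even dimensions the construction of
\cite{CST} gives an invariant Fredholm module for any group preserving a
measurable conformal structure of bounded distortion. Which structures between
these two classes come from a module?

\subsection{Lipschitz regularity}
This hypothesis served only to place the commutators with the phase in
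$\cL^{n,\infty}$. Without it, an even triple still has a Chern character
\cite{CM}, built from the non-unitary representation
$a\mapsto D^{-1}\sigma(a)D$. Our proof of Proposition \ref{mass} uses
unitarity, and we do not know whether Theorem \ref{main} survives.

\subsection{Larger summability degrees}
Everything above concerns the case in which the summability degree equals the
dimension of the current. The hypoelliptic triples show that larger degrees
allow anisotropic geometries. One may ask whether, at its optimal summability
degree, a module forces an invariant filtration of the tangent bundle, with a
conformal structure on each quotient.

\end{document}
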